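\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\hC}{\widehat{\mathcal C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}

\title{Formal deformations of wild automorphisms\\
of prime order in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\def\thefootnote{\relax}\footnotetext{\textbf{Keywords}: versal deformation
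ring, obstruction, wild automorphism, isolated fixed point, lifting to
characteristic zero.}}

\noindent\textbf{Abstract}: We study the versal deformation ring of an
automorphism of order $p$ of $k[[x_1,\dots,x_n]]$ with an isolated fixed point,
in characteristic $p$. We show that the obstruction to lifting modulo $p^2$
bounds the dimension of the components of characteristic zero. We deduce that for
every $p\ge17$ the lifting theorem of Sekiguchi, Oort and Suwa fails in dimension
two. For $p=2$, on the contrary, the versal ring is formally smooth over the Witt
vectors in every dimension, and we compute it. Finally, every action of a finite
$p$-group lifts once one invariant variable is added.

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and
$W=W(k)$. An automorphism of order $p$ of a smooth $k$-variety acts on the
completed local ring $k[[x_1,\dots,x_n]]$ of each of its fixed points. We ask
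whether this local action lifts to characteristic zero, and what its deformation
ring looks like.

For $n=1$ it always lifts, by Sekiguchi, Oort and Suwa (\cite{SeOoSu}). Bertin
and M\'ezard (\cite{BeMe}) introduced the versal deformation ring $R_\sigma$ of
such an automorphism $\sigma$. They computed its dimension, proved that it is
formally smooth for $p=2$, and asked whether it is always a complete
intersection. Later work has enlarged the group. Green and Matignon
(\cite{GrMa}) treated cyclic groups of order $p^2$. Obus and Wewers
(\cite{ObWe}) and Pop (\cite{Po}) treated all cyclic groups, and the recent
preprints \cite{KaRa}, \cite{Ha} concern metacyclic and dihedral groups. These
results rest on Kummer equations over a smooth quotient. When $n\ge2$ and the
fixed point is isolated, the quotient is singular, and few descriptions of the
automorphisms themselves are available. Artin (\cite{Ar}) classified them for
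$p=n=2$. Peskin (\cite{Pe}) and Lorenzini and Schr\"oer (\cite{LoSc}) described
particular families in other cases.

The first result (Theorem \ref{main}) is that \emph{for every $p\ge17$ there are
automorphisms of order $p$ of $k[[x,y]]$, with an isolated fixed point, which do
not lift to characteristic zero.} Since the group has prime order, there is no
tame symmetry to restrict the shape of a lifting, and all liftings have to be
controlled at once. The tool for this is the obstruction to lifting modulo $p^2$.
We show that this class of $H^2$ itself extends to every lifting in
characteristic zero. This bounds the dimension of the components of $R_\sigma$ on
which $p\ne0$ (Proposition \ref{bound}). For $n=1$ the bound is exactly the
dimension found in \cite{BeMe}. For $n=2$ we construct a family in characteristic
$p$ which is too large to lie in such a component. It follows also that
$R_\sigma$ need not be a complete intersection, already for a product of two
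Artin--Schreier automorphisms.

The second result (Theorem \ref{two}) settles the case $p=2$ in all dimensions.
\emph{If the fixed scheme of an involution has finite length $\ell$, its versal
ring is a power series ring over $W$ in $n\ell/2^n$ variables.} In particular all
these involutions lift to $W$.

Lastly we show that the obstruction of Theorem \ref{main} is unstable, and so are
the known obstructions for $p$-groups acting on curves (\cite{Be}, \cite{GrMa}).
\emph{Every action of a finite $p$-group on $k[[x_1,\dots,x_n]]$ lifts to
characteristic zero after adjoining one variable with trivial action} (Theorem
\ref{stable}).

The non-liftable automorphisms are obtained as general members of a family, not
by a closed formula, and the primes $3\le p\le13$ are not settled here. Several
of the methods have older sources. Sorting deformations by the sign of their
weight comes from Pinkham (\cite{Pi}). Exhibiting a family which is too large is
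how Mumford found non-smoothable curve singularities (\cite{Mu}). In the last
section we deform in equal characteristic before lifting, as Pop does, and then
use an approximation argument in the manner of Elkik (\cite{El}).

\section{Local deformations}

Let $\hC$ be the category of complete noetherian local $W$-algebras with residue
field $k$. For a ring $A$ put
$$B_A=A[[x_1,\dots,x_n]],\qquad
\Theta_A=\bigoplus_i B_A\,\partial_i,\qquad \partial_i=\partial/\partial x_i .$$
For $A\in\hC$, an automorphism of $B_A$ means a continuous $A$-algebra
automorphism. It need not preserve the ideal $(x_1,\dots,x_n)$.

Let a finite group $G$ act on $B_k$. A \emph{lifting} to $A\in\hC$ is an action on
$B_A$ reducing to the given one. A \emph{deformation} is a class of liftings
under conjugation by the automorphisms which reduce to the identity. The action
\emph{lifts to characteristic zero} if it has a lifting to some $A\in\hC$ in
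which $p$ is not nilpotent.

The group $G$ acts on vector fields by conjugation. Let $A'\to A$ be a surjection
whose kernel $\gb$ has square zero. The automorphisms of $B_{A'}$ which are
trivial over $A$ are the $1+\xi$ with $\xi\in\Theta_A\otimes_A\gb$. So the
obstruction to extending a lifting from $A$ to $A'$ lies in
$H^2(G,\Theta_A\otimes_A\gb)$, and the tangent space of the deformation functor
is $H^1(G,\Theta_k)$.

Until \S6 the group $G=\langle\sigma\rangle$ has order $p$. Then
$$H^2(G,\Theta)=\Theta^G/N\Theta,\qquad
N\xi=\sum_{i=0}^{p-1}\sigma^{-i}\xi\sigma^i .$$
For a function $f$ we write $\Nm f=\prod_{i=0}^{p-1}\sigma^i(f)$. The \emph{fixed
scheme} is defined by the ideal $I=(\sigma x_1-x_1,\dots,\sigma x_n-x_n)$, and
the fixed point is \emph{isolated} if $B_k/I$ has finite length. In that case $G$
acts freely on the punctured spectrum, so $H^1(G,\Theta_k)$ and $H^2(G,\Theta_k)$
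have finite dimension. Put $h^1(\sigma)=\dim_kH^1(G,\Theta_k)$.

As in \cite[\S2]{BeMe}, Schlessinger's criterion (\cite{Sc}) then gives a versal
deformation ring $R_\sigma$. It is a quotient of a power series ring over $W$ in
$h^1(\sigma)$ variables. We shall use a standard consequence of versality: if a
lifting to $S\in\hC$ defines a smooth morphism from $\mathrm{Hom}(S,\cdot)$ to
the deformation functor, then $S$ is a power series ring over $R_\sigma$.

\section{Components of characteristic zero}

\subsection{An obstruction class which always lifts}

Let $\tau$ be any automorphism of $B_W$ reducing to $\sigma$, with no condition on
its order. The reduction of $(\tau^p-1)/p$ modulo $p$ is a derivation commuting
with $\sigma$. Its class
$$o(\sigma)\in H^2(G,\Theta_k)$$
is the obstruction to lifting $\sigma$ to $W/p^2$. For $n=1$ it is, up to a
scalar, the class computed in \cite[\S4.2]{BeMe}.

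\begin{lem}\label{sen}
Let $\cO$ be the ring of integers of a finite extension of $W[1/p]$, and let
$\sigma_\cO$ be a lifting of $\sigma$ to $\cO$. Then $o(\sigma)$ is the class of
the reduction of a $\sigma_\cO$-invariant vector field $v\in\Theta_\cO$.
\end{lem}

\begin{proof}
Write $\cO=W[[u]]/(E)$, where $E$ is an Eisenstein polynomial multiplied by a unit
so that $E(0)=p$. Reduction modulo $E$ and modulo $u$ gives a surjection
$W[[u]]\to\cO\times_kW$. Lifting coefficients, we obtain an automorphism
$\tilde\sigma$ of $B_{W[[u]]}$ which is $\sigma_\cO$ modulo $E$ and $\tau$ modulo
$u$.

As $\sigma_\cO^p=1$, we have $\tilde\sigma^p=1+E\tilde v$ for a unique linear
operator $\tilde v$. It commutes with $\tilde\sigma$ and satisfies
$$\tilde v(fg)=f\tilde v(g)+g\tilde v(f)+E\,\tilde v(f)\tilde v(g).$$
Hence $v=\tilde v\bmod E$ is an invariant vector field. Setting $u=0$ turns
$\tilde v$ into $(\tau^p-1)/p$, so $v$ has the required reduction.
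\end{proof}

\subsection{An upper bound for the dimension}

Suppose that the fixed point is isolated. Let $s(\sigma)$ be the dimension of the
subspace of $H^2(G,\Theta_k)$ spanned by the classes $\Nm(f)\,o(\sigma)$, for
$f\in B_k$.

\begin{prop}\label{bound}
If $\gp$ is a prime ideal of $R_\sigma$ not containing $p$, then
$$\dim R_\sigma/\gp\le 1+h^1(\sigma)-s(\sigma).$$
\end{prop}

\begin{proof}
Put $h=h^1(\sigma)$ and $d=\dim R_\sigma/\gp-1$. By Cohen's theorem the domain
$R_\sigma/\gp$ is finite over a subring $W[[u_1,\dots,u_d]]$. A prime above
$(u_1,\dots,u_d)$ has height $d$. It defines a homomorphism $R_\sigma\to\cO$,
with $\cO$ as in Lemma \ref{sen}, and hence a lifting of $\sigma$ to $\cO$. Let
$\pi$ be a uniformizer of $\cO$.

The ring $R_\sigma[1/p]$ has dimension at least $d$ at this point. Present
$R_\sigma$ as a quotient of $W[[t_1,\dots,t_h]]$. The kernel of the Jacobian
matrix at our point is then a saturated submodule of $\cO^h$ of rank at least
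$d$. Each of its elements gives a homomorphism $R_\sigma\to\cO[\eps]$, with
$\eps^2=0$, and so a class in $H^1(G,\Theta_\cO)$. The image of this class in
$H^1(G,\Theta_k)=k^h$ is the reduction of that element. Therefore the image of
$H^1(G,\Theta_\cO)$ in $H^1(G,\Theta_k)$ has dimension at least $d$.

Multiplication by $\pi$ on $\Theta_\cO$ gives exact sequences
$$H^1(G,\Theta_\cO)\to H^1(G,\Theta_k)\to H^2(G,\Theta_\cO)[\pi]\to0,$$
$$0\to H^2(G,\Theta_\cO)/\pi\to H^2(G,\Theta_k).$$
The module $H^2(G,\Theta_\cO)$ is killed by $p$, so it has finite length by the
second sequence. Its $\pi$-torsion thus has the same dimension as its quotient by
$\pi$. That quotient contains $\Nm(f)\,o(\sigma)$, which is the class of the
invariant field $\Nm(\tilde f)\,v$ for any lift $\tilde f$ of $f$. The first
sequence now gives $d\le h-s(\sigma)$.
\end{proof}

\begin{rem}
Let $n=1$, let $m$ be the conductor and put $\beta=(m+1)(p-1)$. The computations
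of \cite[\S\S4.1, 4.2]{BeMe} give
$h^1=\lfloor2\beta/p\rfloor-\lceil\beta/p\rceil$ and
$s=\lfloor2\beta/p\rfloor-m-1$. The bound is then $1+\lfloor(m+1)/p\rfloor$,
which is the dimension of $R_\sigma$ by \cite[\S5.3]{BeMe}.
\end{rem}

\section{The case of surfaces}

In this section $n=2$, $p\ge5$ and $m=p+1$. Let $\tau$ be the automorphism of
$W[[x,y]]$ given by
$$\tau(x)=x(1+x^m)^{-1/m},\qquad \tau(y)=y(1+y^m)^{-1/m},$$
and let $\sigma_0$ be its reduction. We have $\tau^p(x)=x(1+px^m)^{-1/m}$, and
likewise for $y$. So $\sigma_0$ has order $p$, and $o(\sigma_0)$ is the class of
$$D=-x^{m+1}\partial_x-y^{m+1}\partial_y .$$
We first estimate the cohomology of $\sigma_0$. Then we show that its
deformations of high weight are unobstructed in characteristic $p$, and we
compare their number with Proposition \ref{bound}.

\subsection{The graded tangent space}

The \emph{weight} of a homogeneous operator is the amount by which it raises
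degrees. Thus $x^\alpha y^\beta\partial_x$ and $x^\alpha y^\beta\partial_y$ have
weight $\alpha+\beta-1$. We define their \emph{level} to be
$\lfloor\alpha/m\rfloor+\lfloor\beta/m\rfloor$. Note that
\begin{equation}\label{level}
\text{a monomial field of level}\le p-2\text{ has weight}\le pm-3 .
\end{equation}

The leading term of $\sigma_0-1$ is $D$, of weight $m$. Since $(\sigma_0-1)^p=0$
we have $D^p=0$. The operator $\Delta=[D,\cdot\,]$ on $\Theta=\Theta_k$ therefore
satisfies $\Delta^p=0$. Choose, weight by weight, decompositions
\begin{equation}\label{split}
\ker\Delta^{p-1}=\Delta\Theta\oplus H,\qquad
\Theta=\Delta\Theta\oplus H\oplus C,\qquad
\Theta=V\oplus Q,
\end{equation}
where $V=\Delta^{p-1}\Theta$. Let $\pr:\Theta\to V$ be the projection along $Q$.
Write $H=H^-\oplus H^+$, where $H^-$ is the part of weight $\le m$ and $H^+$ is
the part of weight $>m$.

\begin{lem}\label{graded}
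The space $H$ has finite dimension, and $\dim H^-=8p-12$. In weights $\ge pm$ the
kernel of $\Delta$ equals $V$.
\end{lem}

\begin{proof}
By symmetry we consider the multiples of $\partial_x$. Let
$\xi=x^\alpha y^\beta\partial_x$ with $0\le\alpha,\beta\le p$. Define
$a,b\in[0,p-1]$ by $a\equiv2-\alpha$ and $b\equiv-\beta$ modulo $p$. With $X=x^m$
and $Y=y^m$ we have
$$\Delta(X^iY^j\xi)=(a-i)X^{i+1}Y^j\xi+(b-j)X^iY^{j+1}\xi .$$
So $\Delta$ raises the level by one, and it suffices to study each
$k[\Delta]/(\Delta^p)$-module $k[X,Y]\xi=M_a\otimes M_b$. Here $M_a=k[X]$, with
$\Delta X^i=(a-i)X^{i+1}$.

The module $M_a$ is the direct sum of the span of $1,\dots,X^a$ and of a free
module. The tensor product of a free module with any module is free. Hence
$k[X,Y]\xi$ is the direct sum of a graded free module and of
$$J=k[S,T]/(S^{a+1},T^{b+1}),$$
on which $\Delta$ is multiplication by $S+T$, the degree being the level. Free
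modules contribute neither to $\ker\Delta^{p-1}/\Delta\Theta$ nor to
$\ker\Delta/V$. In particular $H$ has finite dimension.

In degree $d\ge p-1$ a basis of $J$ is formed by the $S^iT^{d-i}$ with
$d-b\le i\le a$. The kernel of $S+T$ in that degree is spanned by
$$\sum_i(-1)^iS^iT^{d-i}=(S+T)^{p-1}\,T^{d-p+1}.$$
Together with \eqref{level}, this proves the last assertion.

We now count $H^-$. A class of positive level and of weight $\le m$ requires
$\alpha+\beta\le1$. If $\beta=0$, then $b=0$ and $J$ is generated in level $0$. If
$\beta=1$, then $b=p-1$ and $J$ is free. So there is no such class.

In level $0$ the field $\xi$ contributes if and only if $(S+T)^{p-1}=0$ in $J$,
that is, if and only if $a+b\le p-2$. Its weight is $\le m$ if and only if
$\alpha+\beta\le p+2$. There are three cases.
\begin{itemize}
\item If $\beta=0$, every $\alpha\ne3$ is allowed. This gives $p$ fields.
\item If $\beta\ge1$ and $\alpha\ge3$, then $a+b=2p+2-\alpha-\beta\ge p$. This
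gives none.
\item If $\beta\ge1$ and $\alpha\le2$, then $a+b=p+2-\alpha-\beta$, and the
condition is $\alpha+\beta\ge4$. This gives $(p-3)+(p-2)+(p-1)$ fields.
\end{itemize}
The total is $4p-6$, and the multiples of $\partial_y$ give as many.
\end{proof}

\begin{lem}\label{sbig}
We have $s(\sigma_0)\ge(p+1)(p-2)/2$.
\end{lem}

\begin{proof}
There are $(p+1)(p-2)/2$ pairs of integers $i,j\ge0$ with
$i+\max(j-1,0)\le p-3$. For such a pair, the $\partial_x$-component of
$x^{pi}y^{pj}D$ has level
$$\Big\lfloor\frac{pi+1}{p+1}\Big\rfloor+1+\Big\lfloor\frac{pj}{p+1}\Big\rfloor
\le i+1+\max(j-1,0)\le p-2 .$$
Let $w$ be a nontrivial linear combination of the corresponding fields
$\Nm(x^iy^j)D$. Its leading form $w_0$ is a nontrivial combination of the
$x^{pi}y^{pj}D$, so it involves a monomial of level $\le p-2$. Hence
$w_0\notin V$, and $w_0$ has weight $\le pm-3$.

On the other hand $N=(\theta-1)^{p-1}$, where $\theta$ is conjugation by
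$\sigma_0$. All the weights occurring in $\theta$ are multiples of $m$. So
$N-\Delta^{p-1}$ raises weights by at least $pm$, and its values have weight
$\ge pm-1$. If $w$ belonged to $N\Theta$, then $w_0$ would belong to $V$. Our
classes are therefore independent in $H^2(G,\Theta)$.
\end{proof}

\subsection{A family in characteristic $p$}

Given an automorphism $\gamma$ and a vector field $c$, we write $\gamma+c$ for the
substitution
$$x\mapsto\gamma(x)+c(x),\qquad y\mapsto\gamma(y)+c(y).$$
An automorphism over a $k$-algebra is called \emph{positive} if it is
$\sigma_0+c$, where all the terms of $c$ have weight $>m$. Let $r=\dim H^+$, let
$z=(z_1,\dots,z_r)$ be the coordinates in a homogeneous basis of $H^+$, and let
$h(z)$ be the field with these coordinates.

\begin{lem}\label{family}
There is a positive automorphism $\sigma_z=\sigma_0+h(z)+c(z)$ of $k[z][[x,y]]$,
with $c(z)$ in $C$, such that $\sigma_z^p=1$.
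\end{lem}

\begin{proof}
Let $\gamma$ be positive. Then $\gamma^p-1=(\gamma-1)^p$ has only terms of weight
$>pm$, because $D^p=0$. If it is not zero, its leading term is a vector field $e$
of some weight $t>pm$. As $\gamma^p$ commutes with $\gamma$, we have $[D,e]=0$. By
Lemma \ref{graded}, $e=\Delta^{p-1}c$ with $c$ in $C$, of weight $t-(p-1)m>m$.

Replace $\gamma$ by $\gamma-c$. This changes the operator $\gamma$ by $-c$ and by
terms of higher weight. Since $c$ has weight $>m$, it changes $(\gamma-1)^p$ by
$$-\sum_{i=0}^{p-1}D^i\,c\,D^{p-1-i}=-\Delta^{p-1}c=-e$$
and by terms of weight $>t$. Start from $\sigma_0+h(z)$ and repeat. The weights of
the corrections tend to infinity, so the process converges.
\end{proof}

For each $a\in k^r$ we obtain an automorphism $\sigma_a$ of order $p$ of
$k[[x,y]]$, and for $a=0$ this is $\sigma_0$. The leading forms of
$\sigma_ax-x$ and $\sigma_ay-y$ are $-x^{m+1}$ and $-y^{m+1}$. So the fixed point
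of $\sigma_a$ is isolated.

\subsection{A versal deformation along the family}

Lift homogeneous bases of the summands in \eqref{split} to $W$. For a $W$-module
$M$, let $\Theta_M$ be the module of formal vector fields with coefficients in
$M$. It inherits these decompositions, with summands $H_M$, $C_M$, $V_M$ and so
on, and the projection $\pr$. For an automorphism $\gamma$, let $F(\gamma)$ be the
field with values $\gamma^px-x$ and $\gamma^py-y$ on $x$ and $y$.

Suppose that $\gamma^p=1$. Let $\iota(\xi)$ be the field with values
$\gamma(\xi x)$ and $\gamma(\xi y)$, so that
$\gamma\circ(1+\eps\xi)=\gamma+\eps\iota(\xi)$ when $\eps^2=0$. Then
\begin{align*}
F(\gamma+\eps c)&=\eps L_\gamma(c),&
L_\gamma(\iota\xi)&=\sum_{i=0}^{p-1}\gamma^{-i}\xi\gamma^i,\\
(1-\eps\eta)\,\gamma\,(1+\eps\eta)&=\gamma+\eps\delta_\gamma(\eta),&
\delta_\gamma(\eta)&=\iota(\eta-\gamma^{-1}\eta\gamma).
\end{align*}
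If $\gamma$ is positive over a $k$-algebra $A$, the leading terms of
$\delta_\gamma$ and $L_\gamma$ are $\Delta$ and $\Delta^{p-1}$. Induction on the
weight then shows that, for every $A$-module $M$,
\begin{equation}\label{linear}
\pr\circ L_\gamma:C_M\to V_M\ \text{ is bijective},\qquad
\Theta_M=\delta_\gamma\Theta_M+H_M+C_M .
\end{equation}

\begin{lem}\label{hensel}
Let $A$ be a noetherian $W$-algebra, complete for an ideal $\ga$ containing $p$.
Let $\bar\gamma=\sigma_0+\bar h+\bar c$ be positive of order $p$ over $A/\ga$,
with $\bar h\in H_{A/\ga}$ and $\bar c\in C_{A/\ga}$. For every lift $h\in H_A$ of
$\bar h$ there is a unique lift $c\in C_A$ of $\bar c$ such that
$\pr F(\tau+h+c)=0$.
\end{lem}

\begin{proof}
The constant terms of these substitutions lie in $\ga$, so they can be composed.
The equation holds modulo $\ga$. For $j\ge1$, adding to $c$ a field $c'$ with
coefficients in $\ga^j$ changes $F$ by $L_{\bar\gamma}(c')$ modulo $\ga^{j+1}$.
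Existence and uniqueness follow by induction on $j$ from \eqref{linear}, with
$M=\ga^j/\ga^{j+1}$.
\end{proof}

Let $z'$ be coordinates on $H^-$, and let $\cA$ be the completion of $W[z,z']$
for the ideal $\ga=(p,z')$. Thus $\cA/\ga=k[z]$. Apply Lemma \ref{hensel} to
$\sigma_z$ and to the field $h$ with coordinates $(z,z')$. We get an automorphism
$\Gamma$ over $\cA$.

Let $\cR$ be the quotient of $\cA$ by the ideal generated by all the coefficients
of $F(\Gamma)$. Then $\Gamma^p=1$ over $\cR$. By Lemma \ref{family} we still have
$\cR/\ga=k[z]$.

\begin{lem}\label{versal}
Let $A'\to A$ be a surjection in $\hC$, and let $\varphi:\cR\to A$ be a
$W$-homomorphism sending $\ga$ into the maximal ideal. Let $\gamma'$ be an
automorphism of order $p$ over $A'$ lifting $\varphi(\Gamma)$. Then $\varphi$
lifts to $\varphi':\cR\to A'$ in such a way that $\varphi'(\Gamma)$ is conjugate
to $\gamma'$ by an automorphism which is trivial over $A$.
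\end{lem}

\begin{proof}
Let $\gb$ be the kernel of $A'\to A$ and $\gm$ the maximal ideal of $A'$. Write
$\gamma'=\tau+\xi$. The component of $\xi$ in $(\Delta\Theta)_{A'}$ has
coefficients in $\gb$. If its coefficients lie in $\gb\gm^j$, then by
\eqref{linear} we can move them into $\gb\gm^{j+1}$ by a conjugation congruent to
the identity modulo $\gb\gm^j$.

In the limit we may assume that $\gamma'=\tau+h'+c'$, with $h'\in H_{A'}$ and
$c'\in C_{A'}$. Define $\cA\to A'$ by sending $(z,z')$ to the coordinates of $h'$.
By the uniqueness in Lemma \ref{hensel}, it sends $\Gamma$ to $\gamma'$. Since
$F(\gamma')=0$, it factors through $\cR$.
\end{proof}

\subsection{Comparison of dimensions and conclusion}

Let $\widehat\cR$ be the completion of $\cR$ at the maximal ideal $(p,z,z')$. By
Lemma \ref{versal} it is smooth over the deformation functor of $\sigma_0$. Hence
$$\widehat\cR\cong R_{\sigma_0}[[u_1,\dots,u_e]]$$
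for some $e\ge0$. Comparing tangent spaces gives
$h^1(\sigma_0)+e\le\dim H=r+8p-12$.

Every prime of $\widehat\cR$ contains the extension of a minimal prime of
$R_{\sigma_0}$. So Proposition \ref{bound} and Lemma \ref{sbig} show that, for
every prime $\gq$ of $\widehat\cR$ not containing $p$,
\begin{equation}\label{final}
\dim\widehat\cR/\gq\le r+1-\frac{p^2-17p+22}{2}.
\end{equation}
For $p\ge17$ the right-hand side is at most $r-10$.

\begin{thm}\label{main}
Let $p\ge17$. There is a nonzero polynomial $f\in k[z]$ such that $\sigma_a$ does
not lift to characteristic zero whenever $f(a)\ne0$. In particular $k[[x,y]]$ has
automorphisms of order $p$, with an isolated fixed point, which do not lift to
characteristic zero.
\end{thm}

\begin{proof}
Suppose that $\cR$ has a prime $\gp\subset\ga$ with $p\notin\gp$. Since
$\cR/\ga=k[z]$, the domain $\cR/\gp$ has dimension at least $r+1$ at $(p,z,z')$.
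Its completion has the same dimension, and $p$ is not a zero divisor in it. So
$\widehat\cR$ has a prime $\gq$ with $p\notin\gq$ and
$\dim\widehat\cR/\gq\ge r+1$. This contradicts \eqref{final}.

Hence $p$ is nilpotent in the localization $\cR_\ga$. There are thus an element
$g\in\cR\smallsetminus\ga$ and an integer $\nu$ with $p^\nu g=0$. Let $f$ be the
image of $g$ in $k[z]$.

Assume that $f(a)\ne0$ and that $\sigma_a$ has a lifting to $A'\in\hC$. By Lemma
\ref{versal} with $A=k$, evaluation at $a$ lifts to a homomorphism $\cR\to A'$.
The image of $g$ is a unit, so $p^\nu=0$ in $A'$.
\end{proof}

The analogue in two variables of the complete intersection question of
\cite[\S5.3]{BeMe} has a negative answer.

\begin{cor}
For $p\ge17$ the ring $R_{\sigma_0}$ is neither flat over $W$ nor
equidimensional. In particular it is not Cohen--Macaulay, and not a complete
intersection.
\end{cor}

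\begin{proof}
We may argue on $\widehat\cR$. Its quotient $k[[z]]$ has dimension $r$, so by
\eqref{final} it has a component of dimension $\ge r$ on which $p=0$. On the
other hand $\sigma_0$ lifts to characteristic zero, one factor at a time, by
\cite{SeOoSu}. So there is also a component on which $p\neq0$, and its dimension
is at most $r-10$.
\end{proof}

\section{The case $p=2$}

Now $p=2$, the dimension $n$ is arbitrary, and $\sigma$ is an involution of
$B=B_k$ whose fixed scheme has finite length $\ell$. We realize $\sigma$ as the
restriction of a permutation of variables to a subscheme defined by $n$ invariant
equations. Such equations can be deformed freely.

\subsection{The invariants}

Let $\gm$ be the maximal ideal of $B$. Put $\Tr=1+\sigma$, $f_i=\Tr x_i$ and
$N_i=\Nm x_i$. The $f_i$ are invariant, and they form a regular sequence
generating $I$. For $h\in B$, Taylor's formula gives
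\begin{equation}\label{taylor}
\Tr h\equiv\sum_jf_j\,\partial_jh\pmod{I^2}.
\end{equation}
Moreover
\begin{equation}\label{norm}
N_i=x_i^2+x_if_i\equiv x_i^2\pmod{\gm I}.
\end{equation}
Put $B_0=k[[x_1^2,\dots,x_n^2]]$ and $I_0=I\cap B_0$.

\begin{lem}\label{inv}
We have $I=I_0B$, and so $\dim_kB_0/I_0=\ell/2^n$. Reduction modulo $I$ induces
an isomorphism $B^G/\Tr B\cong B_0/I_0$.
\end{lem}

\begin{proof}
The $B/I$-module $I/I^2$ is free on the $f_j$. So \eqref{taylor} shows that
$\partial_jh\in I$ for every invariant $h$. Applied to the $f_i$, this shows that
$I$ is stable under the $\partial_j$.

The $B_0$-module $B$ is free on the squarefree monomials, and the operators $x_j$
and $\partial_j$ generate the algebra $\mathrm{End}_{B_0}(B)$. Hence $I=I_0B$.
Thus $B/I=(B_0/I_0)\otimes_k\Lambda$, where $\Lambda$ is the span of the
squarefree monomials.

The image of $B^G$ in $B/I$ is killed by the $\partial_j$, so it lies in
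$B_0/I_0$. By \eqref{norm} it is all of $B_0/I_0$. It remains to see that
$B^G\cap I=\Tr B$.

The graded ring of $B$ for the $I$-adic filtration is $(B/I)[F_1,\dots,F_n]$,
where $F_j$ is the class of $f_j$. As the $f_j$ are invariant, $\Tr$ maps $I^d$
into $I^{d+1}$, and it induces $\sum F_j\partial_j$ on the graded ring. This is
the tensor product of $B_0/I_0$ with the Koszul complex
$\Lambda\otimes k[F_1,\dots,F_n]$, which is exact in positive degree in the $F_j$.
So for $d\ge1$ an invariant in $I^d$ is congruent modulo $I^{d+1}$ to the trace of
an element of $I^{d-1}$. We conclude by completeness.
\end{proof}

Let $P=k[[x_1,\dots,x_n,y_1,\dots,y_n]]$, with the involution exchanging $x_i$ and
$y_i$. Sending $x_i$ to $x_i$ and $y_i$ to $\sigma x_i$ defines an equivariant
surjection $P\to B$. Let $J$ be its kernel. We write $xy$ for the tuple
$(x_1y_1,\dots,x_ny_n)$.

\begin{prop}\label{normal}
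The ideal $J$ is generated by $n$ invariant elements
$$E_j=h_j(x)+h_j(y)+\varphi_j(xy),$$
where $h_1,\dots,h_n$ is a regular system of parameters of $B$.
\end{prop}

\begin{proof}
Since $B$ is flat over $B_0$ and $I=I_0B$, the ideal $I_0$ has $n$ generators
$\varphi_j(x_1^2,\dots,x_n^2)$. By \eqref{norm} and Nakayama's lemma the
invariants $\varphi_j(N_1,\dots,N_n)$ generate $I$. By Lemma \ref{inv} they are
traces $\Tr h_j$, and we may take $h_j\in\gm$.

By \eqref{taylor} the matrix $(\partial_ih_j)$ is invertible. So the $E_j$ lie in
$J$ and have independent linear parts. The ring $P/(E_1,\dots,E_n)$ is regular of
dimension $n$ and surjects onto $B$. It is therefore equal to $B$.
\end{proof}

\subsection{Determination of the versal ring}

\begin{thm}\label{two}
Let $p=2$, and let $\sigma$ be an involution of $k[[x_1,\dots,x_n]]$ whose fixed
scheme has finite length $\ell$. Then $2^n$ divides $\ell$, and $R_\sigma$ is a
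power series ring over $W$ in $n\ell/2^n$ variables. In particular $\sigma$ lifts
to $W$.
\end{thm}

\begin{proof}
By Proposition \ref{normal} the $G$-module $\mathrm{Hom}_B(J/J^2,B)$ is $B^n$. In
the exact sequence
$$0\to\Theta_k\to\bigoplus_i\big(B\,\partial_{x_i}\oplus B\,\partial_{y_i}\big)
\to\mathrm{Hom}_B(J/J^2,B)\to0$$
the middle term is an induced $G$-module. So the connecting map gives an
isomorphism
\begin{equation}\label{KS}
(B^G/\Tr B)^n\cong H^1(G,\Theta_k).
\end{equation}
For $g_1,\dots,g_n\in P^G$, it sends the image of $(g_j)$ to the class of the
first order deformation defined by the equations $E_j+\eps g_j$.

Choose monomials $\psi_\nu$, for $1\le\nu\le\ell/2^n$, such that the
$\psi_\nu(x_1^2,\dots,x_n^2)$ form a basis of $B_0/I_0$. Lift $h_j$ and
$\varphi_j$ to series $\tilde h_j$ and $\tilde\varphi_j$ over $W$. Over
$A=W[[t_{j\nu}]]$ consider the invariant equations
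$$\tilde h_j(x)+\tilde h_j(y)+\tilde\varphi_j(xy)
+\sum_\nu t_{j\nu}\,\psi_\nu(xy)=0,\qquad1\le j\le n .$$
Their Jacobian matrix with respect to $y$ is invertible, so they define the
quotient $B_A$ of $A[[x,y]]$. The exchange of $x$ and $y$ induces on it an
involution lifting $\sigma$.

By Lemma \ref{inv} and \eqref{KS}, a corresponding homomorphism $R_\sigma\to A$ is
bijective on tangent spaces. So it is surjective, and $R_\sigma$ is a quotient of
a power series ring over $W$ in as many variables as $A$. A surjection between
two such power series rings is an isomorphism. Hence $R_\sigma\cong A$.
\end{proof}

\section{Adding a variable}

In this section $G$ is a finite $p$-group, and nothing is assumed about fixed
points.

\subsection{A deformation of the trivial action}

\begin{lem}\label{free}
There is a $k[[u]]$-linear action of $G$ on $k[[u,w]]$, trivial modulo $u$, such
that $\sum_{g\in G}g(\theta)=u^d$ for some $\theta\in k[[u,w]]$ and some $d\ge0$.
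\end{lem}

\begin{proof}
By a theorem of Witt (\cite{Wi}), every finite $p$-group is a Galois group over a
field of Laurent series over $k$. So $G$ acts faithfully on a ring $k[[t]]$. For
$g\ne1$, the series $g(t)-t$ has some order $i(g)\ge2$.

Substitute $t=u(1+w)$. The formula $g(w)=g(t)/u-1$ extends the action to
$k[[u,w]]$, and $g(w)-w$ is the product of $u^{i(g)-1}$ with a unit. Put
$$d=\sum_{g\ne1}\big(i(g)-1\big),\qquad
\theta=\frac{u^d\,w^{|G|-1}}{\prod_{g\ne1}\big(w-g(w)\big)}\in k[[u,w]] .$$
Lagrange's interpolation formula gives $\sum_gg(\theta)=u^d$.
\end{proof}

\subsection{Lifting the product action}

\begin{thm}\label{stable}
For every finite $p$-group $G$ there is an integer $e$ with the following
property. Let $G$ act on $k[[x_1,\dots,x_n]]$, and extend the action to
$k[[x_1,\dots,x_n,w]]$ by fixing $w$. Then the extended action lifts to
$W[p^{1/e}]$.
\end{thm}

\begin{proof}
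Take $d$ as in Lemma \ref{free}, and put $e=2d+1$ and $\cO=W[u]/(u^e-p)$. Then
$\cO/u^e=k[u]/u^e$. Let $\rho_e$ be the lifting to $\cO/u^e$ in which $G$ acts on
the $x_i$ as given and on $w$ as in Lemma \ref{free}.

Let $M$ be the module of vector fields in the $n+1$ variables over
$\cO/u^{d+1}$, with the action defined by $\rho_e$. Multiplication by $u^d$ on $M$
is the sum of the conjugates under $G$ of multiplication by $\theta$. Such a sum
induces zero on cohomology in positive degrees (\cite[XII.2]{CaEi}). So $u^d$
kills $H^2(G,M)$.

Suppose that $r\ge e$, and that $\rho_r$ is a lifting to $\cO/u^r$ which agrees
with $\rho_e$ modulo $u^{d+1}$. Lift each $\rho_r(g)$ to an automorphism
$\tilde g$ over $\cO$, and write
$$\tilde g\,\tilde h\equiv\big(1+u^rc(g,h)\big)\,\widetilde{gh}\pmod{u^{2r}}.$$
Then $c$ is a $2$-cocycle modulo $u^r$, and it defines a class in $H^2(G,M)$.

The kernel of $\cO/u^{r+1}\to\cO/u^{r-d}$ has square zero, since
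$2(r-d)\ge r+1$, and it is isomorphic to $\cO/u^{d+1}$. The obstruction to
extending $\rho_r\bmod u^{r-d}$ to $\cO/u^{r+1}$ is the class of $u^dc$ in
$H^2(G,M)$, which is zero. We obtain a lifting $\rho_{r+1}$ congruent to $\rho_r$
modulo $u^{r-d}$, and $r-d\ge d+1$. The sequence $(\rho_r)$ converges to a lifting
over $\cO$.
\end{proof}

\begin{rem}
The automorphisms of Theorem \ref{main} thus become liftable on a threefold, where
their fixed locus is a curve. It remains open whether every automorphism of order
$p$ of $k[[x,y]]$ with an isolated fixed point lifts when $3\le p\le13$. For
$p=2$ it does, by Theorem \ref{two}.
\end{rem}

\end{document}
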